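\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\newcommand{\sA}{\mathscr A}
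\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title[Counting abelian varieties in small characteristic]{Counting abelian varieties by Faltings height in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an asymptotic formula, with a power saving, for the number of semistable abelian varieties of dimension $g$ and Faltings height at most $h$ over a global function field of characteristic $p$, provided that $g>96(p-1)$ and the constant field $\F_q$ is large in terms of $g$. The count has order $q^{gh/(p-1)}$, and almost all of the abelian varieties counted are supersingular.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of abelian varieties of bounded Faltings height when the characteristic is small compared to the dimension. We determine this number asymptotically for semistable abelian varieties, and we describe those which make up the main term.

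We fix a finite field $k=\F_q$ of characteristic $p$ and a smooth projective geometrically connected curve $C$ over $k$, with genus $\gamma$ and function field $K$.

\begin{definition}
Let $A$ be an abelian variety over $K$ and let $\sA\to C$ be the identity component of its N\'eron model. Write $\sL(A)$ for the vector bundle $\Lie(\sA/C)$. The \emph{Faltings height} of $A$ is $\height(A):=-\deg \sL(A)$. We call $A$ \emph{semistable} if $\sA$ is a semi-abelian scheme. Let $N_g(h)$ be the number of $K$-isomorphism classes of semistable abelian varieties of dimension $g$ with $\height(A)\le h$. No polarization is part of the data.
\end{definition}

Ellenberg, Satriano, and Zureick-Brown \cite{ESZB} attach heights to vector bundles on stacks, in order to predict the answers to counting problems of this kind. Landesman \cite{Lan} showed that in characteristic $3$ no such height equals the Faltings height of elliptic curves. The obstruction comes from wild twists of the supersingular curve. The corresponding question for abelian varieties, in characteristic small relative to $g$, is raised in \cite[\S3]{ESZB}. For semistable abelian varieties the stable and unstable heights agree, so this difficulty does not arise, and one can ask the counting question directly.

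\begin{question}\label{question:main}
How does $N_g(h)$ grow with $h$, and what does a typical abelian variety of large height look like?
\end{question}

The finiteness of $N_g(h)$ is due to Zarhin and Moret-Bailly; see \cite{MB85}. Elliptic curves can be counted using Weierstrass equations, and there are about $q^{10h}$ of height at most $h$, even in characteristics $2$ and $3$ \cite{dJ,BPS,Ach}. Hortsch \cite{Hor} proved the analogous result over $\Q$. We know of no asymptotic formula in the literature for any $g\ge2$. We answer Question~\ref{question:main} when $g$ is large compared to $p$ and $q$ is large. Supersingular objects are again responsible for the outcome.

\begin{definition}
An abelian variety $A_0$ over $K$ is \emph{superspecial} if the $p$th power map on $\Lie A_0$ is zero. By \cite{Oort}, it is equivalent to ask that $A_0$ be geometrically a product of supersingular elliptic curves. A \emph{Moret-Bailly variety} is a quotient of a semistable superspecial abelian variety by a $K$-subgroup scheme of its Frobenius kernel.
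\end{definition}

The name refers to the pencils of abelian surfaces in \cite{MB81}.

\begin{theorem}\label{theorem:main}
For every $g$ there are constants $q_0$ and $\delta>0$ with the following property. If $g>96(p-1)$ and $q\ge q_0$, then
\[
N_g(h)=\kappa\, q^{g\lfloor h/(p-1)\rfloor}\left(1+O(q^{-\delta h})\right),
\]
where $\kappa>0$ is given by \eqref{equation:kappa}. All but a proportion $O(q^{-\delta h})$ of the abelian varieties counted by $N_g(h)$ are Moret-Bailly varieties.
\end{theorem}

We prove this in \S\ref{subsection:proof-main}. To describe $\kappa$, let $\zeta$ be the zeta function of $C$, and for $1\le r<g$ put
\[
\kappa_r:=\frac{\#\Pic^0(C)}{q-1}\;q^{(r(g-r)+1)(1-\gamma)}\;
\frac{\zeta(2)\cdots\zeta(r)}{\zeta(g-r+1)\cdots\zeta(g)}.
\]
For $A_0$ superspecial, let $\Gamma(A_0)$ be the image of $\Aut(A_0)$ in $\operatorname{PGL}(\Lie A_0)$. This group is finite, since $\End(A_0)$ acts on $\Lie A_0$ through $\End(A_0)/p$. Then
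\begin{equation}\label{equation:kappa}
\kappa:=\frac{\kappa_1+\cdots+\kappa_{g-1}}{1-q^{-g}}\sum_{A_0}\frac1{\#\Gamma(A_0)},
\end{equation}
where $A_0$ runs over the finitely many semistable superspecial abelian varieties of dimension $g$ over $K$. The sum is nonempty because there is a supersingular elliptic curve over $\F_p$.

\begin{corollary}\label{corollary:bsd}
Under the hypotheses of Theorem~\ref{theorem:main}, $100\%$ of semistable abelian varieties of dimension $g$, ordered by Faltings height, lie in a fixed finite set of supersingular isogeny classes, have good reduction everywhere, and satisfy the Birch and Swinnerton-Dyer conjecture. If $K=\F_q(t)$, then $100\%$ have rank $0$.
\end{corollary}

The exponent $g/(p-1)$ grows with the dimension. Our second result shows that this growth is caused entirely by isogenies.

\begin{theorem}\label{theorem:isogeny-classes}
Let $g$ and $p$ be arbitrary, let $\epsilon>0$, and suppose $q$ is large in terms of $g$, $p$, and $\epsilon$. The abelian varieties counted by $N_g(h)$ lie in $O(q^{(96+\epsilon)h})$ isogeny classes, and $O(q^{(96+\epsilon)h})$ of them are ordinary.
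\end{theorem}

Our arguments do not cover additive reduction or small $q$, and we do not expect $96$ to be optimal. Some lower bound on $g/(p-1)$ is to be expected, since products of an elliptic curve with a fixed abelian variety have exponent $10$.

\begin{question}
Is the growth exponent $\max(10,g/(p-1))$ for all $g\geq 2$, $p$, and $q$, even when additive reduction is allowed?
\end{question}

\subsection{Idea of the proof of Theorem~\ref{theorem:main}}
Let $\fa(A)\subset\sL(A)$ be the kernel of the $p$th power map, and let $m(A)$ be the largest degree of a subsheaf of $\fa(A)$.

If $m(A)$ and $m(A^\vee)$ are small, then $A$ has few deformations once its places of bad reduction are fixed. There are at most $96\height(A)$ such places, by Zarhin's trick and a theorem of Shepherd-Barron. B\'ezout's theorem turns this into a count. It loses an exponential factor whose base is independent of $q$, and, as in \cite{EVW}, we absorb that factor by taking $q$ large.

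If $m(A)$ is large, we lower the height by dividing by the corresponding subgroup scheme. Quotients by positive parts of the Lie algebra were used by R\"ossler \cite{Ros} and Yuan \cite{Yuan}. The new point is a sharp bound on the number of ways to undo such a quotient, which holds provided we first replace $A$ by $A^\vee$ if necessary, so that $m(A)\ge m(A^\vee)$. A step which lowers the height by $(p-1)m$ can then be undone in at most about $q^{am}$ ways, where $a$ is the rank of $\fa$ for the dual of the quotient. We have $a=g$ only in the superspecial case, so every other step loses a power of $q$.

\subsection{Overview}
Section~\ref{section:review} collects the facts we need about heights and isogenies. In Section~\ref{section:reduction} we deduce the results above from three estimates. These are proved in Sections~\ref{section:bundles}, \ref{section:mb}, and \ref{section:rigid}.

\section{Review of heights and inseparable isogenies}\label{section:review}

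\begin{notation}
From now on, abelian varieties over $K$ are semistable, homomorphisms are defined over $K$, and abelian varieties are counted up to isomorphism. A subbundle is a saturated subsheaf. For a vector bundle $E$ on $C$, let $\deg^+E\ge0$ be the largest degree of a subsheaf of $E$, the zero subsheaf included.

The constants implicit in $O(\cdot)$ and $\ll$ may depend on $C$ and $g$, and hence on $q$. The letter $c$ denotes a positive constant depending \emph{only on $g$ and $p$}, which may change between occurrences.
\end{notation}

Semistability is invariant under isogeny, and an isogeny of degree prime to $p$ induces an isomorphism on $\sL$. We have $\height(A^\vee)=\height(A)$; see \cite[Chapter IX]{MB85} or \cite[Proposition 2.16]{GLP}. Zarhin's trick \cite{Zar} states that $(A\times A^\vee)^4$ has a principal polarization.

\begin{lemma}\label{lemma:bad-places}
The set $S$ of places of bad reduction of $A$ has degree at most $96\height(A)$. In particular, $\height(A)\ge0$.
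\end{lemma}

\begin{proof}
Choose a principal polarization on $B=(A\times A^\vee)^4$. Then $B$ defines a map from $C$ to the perfect cone compactification of the moduli space. Let $\lambda$ be the Hodge class and $D$ the boundary class. Shepherd-Barron \cite[Theorem 0.1]{SB} proved that $12\lambda-D$ is nef, over any field.

The degree of $\lambda$ on $C$ is $\height(B)=8\height(A)$. The monodromy form $b_v$ of $B$ at $v\in S$ is integral, positive semidefinite, and nonzero. Let $\Omega$ be the convex hull of all such forms. The perfect cone decomposition consists of the cones over the faces of $\Omega$ \cite[\S1]{SB}, so the intersection multiplicity with $D$ at $v$ is $\sup\{t>0: b_v/t\in\Omega\}\ge1$. Hence $\deg S\le D\cdot C\le 96\height(A)$.
\end{proof}

\begin{definition}
The kernel of the $p$th power map on $\Lie A$ is a $K$-subspace. Let $\fa(A)\subset\sL(A)$ be the subbundle with this generic fiber, and put $m(A):=\deg^+\fa(A)$. A subbundle $W\subset\fa(A)$ of rank $r$ is the Lie algebra of a unique finite flat subgroup scheme $G_W\subset\sA$ of height one, which is locally isomorphic to $\alpha_p^r$. We write $A/W$ for the quotient of $A$ by the generic fiber of $G_W$.
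\end{definition}

Thus $A$ is superspecial exactly when $\fa(A)=\sL(A)$, and the Moret-Bailly varieties are the $A_0/W$ with $A_0$ superspecial. The height formula in the next lemma also appears in \cite{Yuan}.

\begin{lemma}\label{lemma:isogeny}
Let $W\subset\fa(A)$ be a subbundle and let $A'=A/W$.
\begin{enumerate}
\item We have $\height(A')=\height(A)-(p-1)\deg W$, and $\fa(A)/W$ is a subbundle of $\fa(A')$.
\item There is a subbundle $N\subset\fa(A'^\vee)$ with $N\simeq W^\vee$ and $A^\vee\simeq A'^\vee/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient $\sA/G_W$ is semi-abelian, so it equals $\sA'$. The group $G_W$ is the kernel of $\sA\to\sA'$, and it is also the kernel of Frobenius on the vector group $W$. Computing its Lie complex from these two resolutions gives an exact sequence
\[
0\to W\to\sL(A)\to\sL(A')\to F^*W\to0,
\]
where $F$ is the absolute Frobenius of $C$. Part (1) follows, since the middle map commutes with $p$th powers.

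The kernel of the dual isogeny $A'^\vee\to A^\vee$ is Cartier dual to $\alpha_p^r$, so it is again $\alpha_p^r$. Hence $A^\vee=A'^\vee/N$ for a subbundle $N\subset\fa(A'^\vee)$. The Poincar\'e biextensions extend uniquely to the identity components of the N\'eron models \cite[Expos\'e VIII, 7.1]{SGA7}. Therefore the pairing between the two kernels extends to a pairing $G_W\times G_N\to\mathbb G_m$ over $C$. The Cartier dual of $G_W$ has Lie algebra $W^\vee$, so we obtain a map $N\to W^\vee$ which is generically an isomorphism. Applying (1) to both isogenies and using the invariance of height under duality gives $\deg N=-\deg W$. So the map is an isomorphism.
\end{proof}

\begin{lemma}\label{lemma:m}
We have $m(A)\le\height(A)/(p-1)$, and every invertible subsheaf of $\sL(A)$ has degree at most $m(A)$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lemma:isogeny}(1), because heights are nonnegative. For the second, let $L\subset\sL(A)$ be an invertible subsheaf of maximal degree, which we may assume is positive. The $p$th power map gives a linear map $L^{\otimes p}\to\sL(A)$. This vanishes by maximality, so $L\subset\fa(A)$.
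\end{proof}

\begin{lemma}\label{lemma:superspecial}
A superspecial abelian variety has height $0$. The dual of a Moret-Bailly variety is a Moret-Bailly variety.
\end{lemma}

\begin{proof}
Let $A_0$ be superspecial and let $A_1$ be the dual of $A_0/\sL(A_0)$. By Lemma~\ref{lemma:isogeny}(2), $\fa(A_1)$ has a subbundle isomorphic to $\sL(A_0)^\vee$. By rank, this subbundle is all of $\sL(A_1)$. So $A_1$ is superspecial and $\height(A_1)=-\height(A_0)$, which forces both heights to vanish.

If $A=A_0/W$, then the quotient of $A$ by $\sL(A_0)/W\subset\fa(A)$ is $A_0/\sL(A_0)$. Lemma~\ref{lemma:isogeny}(2) then gives $A^\vee\simeq A_1/N$ for some $N$.
\end{proof}

\section{The reduction to three estimates}\label{section:reduction}

We now state the three estimates and explain why they imply the results of the introduction. The first handles abelian varieties whose height cannot be lowered much in one step.

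\begin{theorem}\label{theorem:rigid}
For $h,\mu\ge0$, the number of abelian varieties $A$ of dimension $g$ with $\height(A)\le h$, $m(A)\le\mu$, and $m(A^\vee)\le\mu$ is $O\left(q^{96h}e^{ch}q^{c\mu}\right)$.
\end{theorem}

We prove this in \S\ref{subsection:proof-rigid}. Together with Lemmas~\ref{lemma:m} and \ref{lemma:superspecial}, it shows that $N_g(h)$ is finite and that there are finitely many superspecial abelian varieties of dimension $g$. The second estimate bounds the number of ways to undo a step.

\begin{proposition}\label{proposition:subbundles}
Let $E$ be a vector bundle of rank $a\le g$ on $C$, and let $m\ge0$. The number of subbundles $N\subset E$ with
\begin{equation}\label{equation:conditions}
\deg N=-m,\qquad \deg^+N=0,\qquad \deg^+(E/N)\le m
\end{equation}
is $O\left((m+1)^gq^{am}\right)$, uniformly in $E$.
\end{proposition}

We prove this in \S\ref{subsection:proof-subbundles}. The third estimate, proved in \S\ref{subsection:proof-mb}, supplies the main term.

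\begin{theorem}\label{theorem:mb}
Let $g\ge2$ and $\eta=1/(2g)$. The height of a Moret-Bailly variety is divisible by $p-1$, and the number of those with dimension $g$ and height $(p-1)m$ is
\[
(1-q^{-g})\kappa\, q^{gm}+O\left(q^{(g-\eta)m}\right).
\]
\end{theorem}

The following lemma connects the estimates.

\begin{lemma}\label{lemma:step}
Suppose $A$ has dimension $g$, is not a Moret-Bailly variety, and satisfies $m:=m(A)\ge m(A^\vee)$. Then $A^\vee\simeq B/N$, where
\[
\height(B)=\height(A)-(p-1)m,\qquad \rk\fa(B)\le g-1,
\]
and $N\subset\fa(B)$ is a subbundle satisfying \eqref{equation:conditions} with $E=\fa(B)$.
\end{lemma}

\begin{proof}
Choose a subsheaf $W\subset\fa(A)$ of degree $m$. By maximality, $W$ is a subbundle and all of its quotients have nonnegative degree. Thus $\deg^+W^\vee=0$. Put $B=(A/W)^\vee$. Lemma~\ref{lemma:isogeny} gives the height of $B$ and a subbundle $N\simeq W^\vee$ of $\fa(B)$ with $A^\vee\simeq B/N$. It also shows that $\fa(B)/N$ embeds in $\fa(A^\vee)$, so
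\[
\deg^+(\fa(B)/N)\le m(A^\vee)\le m.
\]
Finally, $A^\vee$ is not a Moret-Bailly variety, by Lemma~\ref{lemma:superspecial}. So $B$ is not superspecial.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:main}}\label{subsection:proof-main}
Put $\alpha=g/(p-1)$ and $\theta=(\alpha-96)/3>0$. With $c$ the constant of Theorem~\ref{theorem:rigid}, put $\epsilon=\theta/c$ and assume $q\ge e^{c/\theta}$. Only finitely many $p$ satisfy $g>96(p-1)$, so the lower bound on $q$, and the constant $\delta$ below, can be chosen in terms of $g$ alone.

Let $n(h)$ be the number of abelian varieties of dimension $g$ and height exactly $h$. Let $n'(h)$ be the number of these which are not Moret-Bailly varieties. By Theorem~\ref{theorem:rigid}, those with $m(A),m(A^\vee)\le\epsilon h$ number $O(q^{(96+2\theta)h})=O(q^{(\alpha-\theta)h})$. For each remaining $A$ counted by $n'(h)$, Lemma~\ref{lemma:step} applies to $A$ or to $A^\vee$ with some $m>\epsilon h$. The pair $(B,N)$ determines $A$ up to duality. Proposition~\ref{proposition:subbundles} therefore gives
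\[
n'(h)\ll q^{(\alpha-\theta)h}+\sum_{\epsilon h<m\le h/(p-1)} n\bigl(h-(p-1)m\bigr)\,(m+1)^g\,q^{(g-1)m}.
\]
Set $\nu(h)=\max_{0\le j\le h}n(j)q^{-\alpha j}$. Since $\alpha(p-1)=g$, we obtain for $h\ge1$
\begin{equation}\label{equation:recursion}
n'(h)q^{-\alpha h}\ll q^{-\theta h}+\nu(h-1)\,(h+1)^{g+1}q^{-\epsilon h}.
\end{equation}
By Theorem~\ref{theorem:mb}, $n(h)-n'(h)\ll q^{\alpha h}$. Hence $n(h)q^{-\alpha h}\le O(1)+\frac12\nu(h-1)$ for all large $h$, and so $\nu$ is bounded. Now \eqref{equation:recursion} gives $n'(h)\ll q^{(\alpha-\delta)h}$ for any $0<\delta<\min(\theta,\epsilon,\eta/(p-1))$. Summing this bound and Theorem~\ref{theorem:mb} over all heights up to $h$ completes the proof.\qed

\subsection{Proof of Corollary~\ref{corollary:bsd}}
A Moret-Bailly variety $A$ is isogenous to one of the finitely many superspecial $A_0$. It has good reduction everywhere by Lemmas~\ref{lemma:bad-places} and \ref{lemma:superspecial}. Since $A_0$ becomes constant over a finite separable extension of $K$, Milne's theorem \cite{Mil} shows that the $\ell$-primary part of the Tate--Shafarevich group of $A$ is finite for all large $\ell$. By Kato and Trihan \cite{KT}, finiteness for one prime implies the full Birch and Swinnerton-Dyer conjecture. If $C=\mathbb P^1$, the $\ell$-adic Tate module of $A$ is geometrically constant. Then $L(A,s)$ has no zeros, so the rank is $0$.\qed

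\subsection{Proof of Theorem~\ref{theorem:isogeny-classes}}
If $A$ has minimal height in its isogeny class, then so does $A^\vee$, and $m(A)=m(A^\vee)=0$ by Lemma~\ref{lemma:isogeny}(1). If $A$ is ordinary, then $\fa(A)=\fa(A^\vee)=0$. In both cases, apply Theorem~\ref{theorem:rigid} with $\mu=0$ and $q\ge e^{c/\epsilon}$.\qed

\section{Subbundles of vector bundles on $C$}\label{section:bundles}

We begin with a standard substitute for the splitting of vector bundles on $\mathbb P^1$.

\begin{lemma}\label{lemma:splitting}
There is an effective divisor $Z_0$ on $C$ such that every vector bundle $E$ of rank $r\le64g$ admits line bundles $L_1,\dots,L_r$ with
\[
\textstyle\bigoplus_i L_i\subset E\subset\bigoplus_i L_i(Z_0).
\]
The degrees of the $L_i$ determine $E$ up to $O(1)$ possibilities. Moreover, $\#\Aut E\gg\#\End E$.
\end{lemma}

\begin{proof}
The Harder--Narasimhan filtration splits wherever consecutive slopes differ by more than $2\gamma-2$. Hence, up to twisting by line bundles, indecomposable bundles of bounded rank form a bounded family. Since $k$ is finite, there are finitely many of them up to twist, which gives $Z_0$. The second claim holds because $\Pic^0(C)$ and $\sO_{Z_0}^{\,r}$ are finite. For the third, the semisimple quotient of $\End E$ is a product of at most $r$ matrix algebras over finite fields, and at least a quarter of the elements of each are invertible.
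\end{proof}

We call $e_i=\deg L_i$ the \emph{splitting degrees} of $E$, having fixed one choice of the $L_i$ for each $E$. Writing $x^+=\max(x,0)$, we have $\deg E=\sum e_i+O(1)$ and $\deg^+E=\sum e_i^++O(1)$. If $E'$ has splitting degrees $e'_j$, then Riemann--Roch gives
\begin{equation}\label{equation:tensor}
h^0(E\otimes E')=\sum_{i,j}(e_i+e_j')^++O(1)\le \rk E'\cdot\deg^+E+\rk E\cdot\deg^+E'+O(1).
\end{equation}

\subsection{Proof of Proposition~\ref{proposition:subbundles}}\label{subsection:proof-subbundles}
Let $N\subset E$ have rank $r$ and satisfy \eqref{equation:conditions}. Its splitting degrees are at most $O(1)$ and have sum $-m+O(1)$. So there are $O((m+1)^g)$ possibilities for its isomorphism class.

The number of subbundles of $E$ isomorphic to this $N$ is at most
\[
\frac{\#\Hom(N,E)}{\#\Aut N}\le\frac{\#\End N}{\#\Aut N}\cdot\#\Hom(N,E/N)\ll q^{h^0(N^\vee\otimes E/N)}.
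\]
Every quotient of $N$ has degree at least $-m$, so $\deg^+N^\vee=m$. By \eqref{equation:tensor}, the last exponent is at most $(a-r)m+rm+O(1)=am+O(1)$.\qed

\medskip

We also need to count points on a Grassmannian. For the trivial bundle, the asymptotic formula in the next lemma is due to Thunder \cite{Thu}. We include a proof that covers the form we use.

\begin{lemma}\label{lemma:grassmannian}
Let $E$ have rank $g$ and degree $0$, let $1\le r<g$, and let $Y$ be a proper closed subset of the Grassmannian of $r$-planes in $E_K$. The number of subbundles of $E$ of rank $r$ and degree $-m$ is $\kappa_rq^{gm}+O(q^{(g-\eta)m})$. Of these, $O(q^{(g-\eta)m})$ have generic fiber in $Y$. Here the implied constants also depend on $E$ and $Y$.
\end{lemma}

\begin{proof}
Let $N$ be a bundle of rank $r$ and degree $-m$, with splitting degrees $-n_1,\dots,-n_r$, where $n_1\le\dots\le n_r$. Put $\sigma(N)=n_r-n_1$. By Lemma~\ref{lemma:splitting}, $\#\Aut N\gg q^{\sigma(N)}$, and there are $O((\sigma+1)^r)$ such bundles with $\sigma(N)=\sigma$. If $N$ embeds in $E$, then $n_1\ge-O(1)$. There are $O((m+1)^r)$ bundles satisfying this inequality, and each has $\#\Hom(N,E)\ll q^{gm}$.

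For such an $N$, use Lemma~\ref{lemma:splitting} to write maps $N\to E$ as $g\times r$ matrices over $K$. Each entry in column $i$ lies in a fixed subset of $K$ of size $\asymp q^{n_i}$. There is a nonzero polynomial, independent of $N$, which vanishes on all matrices that have rank less than $r$ or column span in $Y$. By the Schwartz--Zippel lemma, it vanishes on $O(q^{gm-n_1})$ of our matrices. After dividing by $\#\Aut N$ and summing over $N$, these matrices contribute
\[
\ll\sum_Nq^{gm-n_r}\ll(m+1)^rq^{gm-m/r}.
\]
This proves the claim about $Y$. It also lets us ignore injectivity when computing the number $a_m$ of all subsheaves of $E$ of rank $r$ and degree $-m$.

If $\sigma(N)\le m/(2r)$ and $m$ is large, then $H^1(N^\vee\otimes E)=0$, so $\#\Hom(N,E)=q^{gm+rg(1-\gamma)}$. The sum of $1/\#\Aut N$ over all $N$ with $\sigma(N)>m/(2r)$ is $O(q^{-\eta m})$. The mass formula of \cite{HN} states that the sum over all bundles of rank $r$ and a given degree is
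\[
\sum_N\frac1{\#\Aut N}=\frac{\#\Pic^0(C)}{q-1}\,q^{(r^2-1)(\gamma-1)}\zeta(2)\cdots\zeta(r).
\]
Consequently $a_m=\kappa_r\,\zeta(g-r+1)\cdots\zeta(g)\,q^{gm}+O(q^{(g-\eta)m})$.

Let $b_m$ be the corresponding number of subbundles, and write $\zeta(s)=Z(q^{-s})$. The subsheaves of finite colength in any bundle of rank $r$ have generating function $\prod_{i=0}^{r-1}Z(q^iT)$. Sorting subsheaves by their saturations gives
\[
\sum_m b_mT^m=\Bigl(\sum_m a_mT^m\Bigr)\prod_{i=0}^{r-1}Z(q^iT)^{-1}.
\]
The product on the right is holomorphic for $|T|<q^{1/2-r}$, so its coefficients are $O(q^{(g-1)m})$. Its value at $T=q^{-g}$ is $1/(\zeta(g-r+1)\cdots\zeta(g))$. Comparing coefficients finishes the proof.
\end{proof}

\section{Counting Moret-Bailly varieties}\label{section:mb}

To pass from Lemma~\ref{lemma:grassmannian} to Theorem~\ref{theorem:mb}, we show that a general quotient $A_0/W$ determines the pair $(A_0,W)$. Let $\Sigma$ be a set of representatives for the superspecial abelian varieties of dimension $g$. It is finite by Theorem~\ref{theorem:rigid}, whose proof does not use this section.

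Suppose $A_0,A_1\in\Sigma$ and $\psi\in\Hom(A_1,A_0)$ is not divisible by $p$. Then $\psi(A_1[p])$ is a nonzero connected subgroup scheme of $A_0$. Its Lie algebra $U_\psi\subset\Lie A_0$ is therefore nonzero. It depends only on $\psi$ modulo $p$, so only finitely many subspaces $U_\psi$ occur.

\begin{definition}
For $A_0\in\Sigma$, a subbundle $W\subset\sL(A_0)$ is \emph{general} if $W_K$ contains none of the $U_\psi$ and is preserved by no nonidentity element of $\Gamma(A_0)$.
\end{definition}

\begin{lemma}\label{lemma:general}
Let $A_0,A_1\in\Sigma$, and let $W_0\subset\sL(A_0)$ and $W_1\subset\sL(A_1)$ be general. Every isomorphism $\iota\colon A_0/W_0\to A_1/W_1$ is induced by an isomorphism $A_0\to A_1$ which carries $W_0$ to $W_1$.
\end{lemma}

\begin{proof}
Let $\pi_0$ and $\pi_1$ be the quotient maps. Since $p$ kills $\ker\pi_1$, there is a homomorphism $\psi\colon A_0\to A_1$ with $\pi_1\psi=p\,\iota\pi_0$. Then $\psi(A_0[p])\subset\ker\pi_1$. As $W_1$ is general, this forces $\psi=p\phi$ for some homomorphism $\phi$, and $\pi_1\phi=\iota\pi_0$. The same argument applied to $\iota^{-1}$ produces an inverse to $\phi$. Finally, $\phi$ carries $\ker\pi_0$ to $\ker\pi_1$.
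\end{proof}

\subsection{Proof of Theorem~\ref{theorem:mb}}\label{subsection:proof-mb}
By Lemmas~\ref{lemma:isogeny} and \ref{lemma:superspecial}, $\sL(A_0)$ has degree $0$ and $\height(A_0/W)=-(p-1)\deg W$. If this height is positive, the rank $r$ of $W$ satisfies $1\le r<g$. For such $r$, the subbundles which are not general have generic fiber in a proper closed subset of the Grassmannian. By Lemma~\ref{lemma:grassmannian}, those of degree $-m$ number $O(q^{(g-\eta)m})$, while the general ones of all ranks number
\[
(\kappa_1+\dots+\kappa_{g-1})q^{gm}+O(q^{(g-\eta)m}).
\]
The group $\Gamma(A_0)$ acts freely on the general subbundles. By Lemma~\ref{lemma:general}, as $A_0$ runs over $\Sigma$, the orbits correspond bijectively to the isomorphism classes of their quotients. Summing over $A_0$ gives the theorem.\qed

\section{Counting abelian varieties with few deformations}\label{section:rigid}

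It remains to prove Theorem~\ref{theorem:rigid}. We first count principally polarized abelian varieties with prescribed bad places. We then bound the number of abelian varieties which Zarhin's trick sends to any one of them.

\begin{proposition}\label{proposition:polarized}
Let $d\le64g$, let $H,\mu\ge0$, and let $S\subset C$ be a finite set of places of degree $s$. Consider principally polarized abelian varieties $B$ of dimension $d$ with good reduction outside $S$ and $\height(B)\le H$, such that every invertible subsheaf of $\sL(B)$ has degree at most $\mu$. Their number is $O\left(e^{c(H+s)}q^{c\mu}\right)$.
\end{proposition}

\begin{proof}
We first fix a moduli space. Choose $n\in\{3,5\}$ different from $p$. Let $X$ be a smooth projective toroidal compactification of the moduli space of principally polarized abelian varieties of dimension $d$ with symplectic level $n$ structure \cite[IV.6.7 and V.5.8]{FC}. After blowing up boundary strata, we may assume that the boundary $D=\sum D_i$ has strict normal crossings. All of this is defined over a finite field $k_0$ and depends only on $d$ and $p$.

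The universal abelian scheme extends to a semi-abelian scheme over $X$. Its Hodge bundle $\omega$ satisfies $\Sym^2\omega\simeq\Omega^1_X(\log D)$, so
\begin{equation}\label{equation:ks}
T_X(-\log D)\subset\omega^\vee\otimes\omega^\vee.
\end{equation}
Since $X$ is obtained from the minimal compactification by normalized blowups supported on the boundary, there is a very ample line bundle
\[
\sO_X(1)=(\det\omega)^{\otimes w}\bigl(-\textstyle\sum w_iD_i\bigr),\qquad w>0,\quad w_i\ge0.
\]
Fix the resulting embedding $X\subset\mathbb P^u$, and fix homogeneous generators for the ideals of $X$ and of each $D_i$.

We next attach some discrete data to $B$. A symplectic basis of $B[n](K^{\mathrm{sep}})$ gives a Galois representation $\rho$ with values in $\operatorname{GL}_{2d}(\Z/n\Z)$. It is unramified outside $S$, and it is tame because inertia acts unipotently. The tame fundamental group of $C\setminus S$ is topologically generated by $2\gamma+s+1$ elements, so there are $O(e^{cs})$ possibilities for $\rho$.

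Fix $\rho$, and let $K'$ be the compositum of $k_0$ with the field cut out by $\rho$. Then $[K':K]\le c$. Let $\pi\colon C'\to C$ be the corresponding cover, and let $k'$ be its constant field, so that $\#k'\le q^c$. The level structure defines a map $f\colon C'\to X$. Semistability gives $f^*\omega^\vee=\pi^*\sL(B)$. The pair $(\rho,f)$ determines the polarized variety $B$ over $K$. Indeed, an isomorphism over $K^{\mathrm{sep}}$ respecting the polarizations and level structures is unique, and is therefore Galois invariant when the two representations agree.

We have $\deg f^*\sO_X(1)\le cH$. Since $\sO_X(j)(-D_i)$ is ample for some fixed $j$, the effective divisors $Z_i:=f^*D_i$ also have degree at most $cH$. They are supported on at most $cs$ points, so there are at most $e^{c(H+s)}$ possibilities for them. There are $O(H+1)$ possibilities for $\det\sL(B)$. Fix all of these data. They determine the line bundle $L=f^*\sO_X(1)$.

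We now count the possible maps $f$. Each is given by a point $x$ of the affine space $V=H^0(C',L)^{u+1}$ over $k'$, which has dimension at most $c(H+1)$. This point lies in the closed subscheme $T\subset V$ defined by the following conditions:
\begin{itemize}
\item each generator of the ideal of $X$, evaluated at $x$, is zero;
\item each generator of the ideal of $D_i$, evaluated at $x$, vanishes on $Z_i$.
\end{itemize}
These are equations of degree at most $c$ on $V$. By B\'ezout's theorem, the sum of the degrees of the geometric irreducible components of $T$ is at most $e^{c(H+1)}$.

Let $x\in T$ come from one of our $B$. A tangent vector to $T$ at $x$ gives a first order deformation of $f$, that is, a section $\xi$ of $f^*T_X$. Only the scalar multiples of $x$ give $\xi=0$. If $t_i$ is a local equation for $D_i$, the second condition says that $\xi(t_i)$ vanishes on $Z_i=f^*D_i$. Thus $\xi(t_i)$ is divisible by $t_i\circ f$ for every $i$, which means that $\xi$ is a section of $f^*T_X(-\log D)$. By Lemma~\ref{lemma:splitting}, $\sL(B)$ embeds in a sum of $d$ line bundles of degree at most $\mu+O(1)$. So \eqref{equation:ks} gives
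\[
\dim_xT\le1+h^0\bigl(C',\pi^*(\sL(B)\otimes\sL(B))\bigr)\le c\mu+O(1).
\]
All of our points therefore lie on components of dimension at most $c\mu+O(1)$. An affine variety of dimension $j$ and degree $b$ has at most $b(\#k')^j$ points with coordinates in $k'$. Hence there are $O(e^{cH}q^{c\mu})$ possibilities for $f$, as required.
\end{proof}

The next lemma is a quantitative form of the argument of Tate and Zarhin which produces endomorphisms from a finiteness theorem; compare \cite{Zar}.

\begin{lemma}\label{lemma:discriminant}
Let $B$ be principally polarized of dimension $8g$. Suppose that at most $M$ principally polarized abelian varieties admit an isogeny of degree prime to $p$ from $B^8$. Then the discriminant of $R=\End(B)$ for the reduced trace has absolute value at most $(2M)^c$.
\end{lemma}

\begin{proof}
Let $x\mapsto x^*$ be the Rosati involution, and let $\tr$ be the trace on a Tate module. On each simple factor of $R\otimes\Q$, this trace is a positive integer multiple of the reduced trace. So it suffices to bound the discriminant for $\tr$.

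Let $|x|$ be the square root of the largest eigenvalue of $x^*x$. This norm is submultiplicative and invariant under the involution, and $|\tr x|\le16g|x|$. For $P\ge2$, let $R'$ be the intersection of $R$ with the $\Q$-algebra generated by the elements of $R$ of norm at most $P$. That algebra is stable under the involution, so its trace form is nondegenerate. It is spanned by products of at most $\rk R\le c$ generators. Hence the discriminant $\Delta$ of $R'$ satisfies $0<|\Delta|\le P^c$, and $\Delta$ has at most $c\log P$ prime factors. We may therefore choose $P\le(2M)^c$ so that at least $M+1$ primes $\ell\le P$ do not divide $2p\Delta$. It is enough to prove that $R'=R$.

Suppose not. Since $R/R'$ is torsion free, there is $\beta\in R$ with $\beta\notin R'+\ell R$ for every prime $\ell$. For each of our $M+1$ primes, let $G\subset B^2[\ell]$ be the graph of $\beta$, and let $G^\perp$ be its orthogonal complement for the Weil pairing. Choose integers $a,b$ with $a^2+b^2\equiv-1\pmod\ell$, and let $J=\left(\begin{smallmatrix}a&b\\-b&a\end{smallmatrix}\right)$ act on $B^2\times B^2$. Then
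\[
\Lambda_\ell:=\{(v+w,\,Jv-Jw): v\in G\times G,\ w\in G^\perp\times G^\perp\}
\]
is a Galois stable maximal isotropic subgroup of $B^8[\ell]$. Let $\pi_\ell\colon B^8\to B_\ell$ be the quotient by $\Lambda_\ell$. Then $B_\ell$ has a principal polarization for which the adjoint $\pi_\ell^*$ satisfies $\pi_\ell^*\pi_\ell=\ell$.

By hypothesis, there is a polarized isomorphism $\iota\colon B_{\ell'}\to B_\ell$ for two distinct primes $\ell,\ell'$ on our list. Put $\phi=\pi_\ell^*\iota\pi_{\ell'}\in M_8(R)$. Then $\phi^*\phi=\ell\ell'$, so the entries of $\phi$ have norm at most $P$ and lie in $R'$. Since $\pi_{\ell'}$ is an isomorphism on $\ell$-torsion,
\[
\phi(B^8[\ell])=\pi_\ell^*(B_\ell[\ell])=\Lambda_\ell.
\]

Let $z$ be any $\F_\ell$-linear endomorphism of $B[\ell](K^{\mathrm{sep}})$ commuting with $R'$. Acting diagonally, $z$ commutes with $\phi$ and so preserves $\Lambda_\ell$. It also preserves the graph of $J$. As $\ell$ is odd, this graph meets $\Lambda_\ell$ in $\{(v,Jv):v\in G\times G\}$. Thus $z$ preserves $G$, which means that $z$ commutes with $\beta$.

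The algebra $R'/\ell$ is semisimple because $\ell\nmid\Delta$. By the double centralizer theorem, $\beta$ acts on $B[\ell]$ as an element of $R'$. Hence $\beta\in R'+\ell R$, a contradiction.
\end{proof}

We turn this into a count using an effective Jordan--Zassenhaus argument, in the spirit of the class index lemma of Masser and W\"ustholz \cite{MW}.

\begin{lemma}\label{lemma:factors}
In the setting of Lemma~\ref{lemma:discriminant}, $B$ has at most $(2M)^c$ direct factors up to isomorphism.
\end{lemma}

\begin{proof}
The functor $\Hom(B,-)$ is fully faithful on direct factors of $B$, and it sends them to direct summands of the right module $R$. So it suffices to count isomorphism classes of $R$-lattices $I$ with $\rk_\Z I\le\rk R$.

Choose a maximal order $\widetilde R\supset R$. The index $j$ of $R$ in $\widetilde R$ and the discriminant of $\widetilde R$ are at most $(2M)^c$. We have $jI\widetilde R\subset I\subset I\widetilde R$, so the isomorphism class of $I\widetilde R$ determines that of $I$ up to $j^c$ possibilities. It thus suffices to count $\widetilde R$-lattices of bounded rank.

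Each simple factor of $\widetilde R$ is Morita equivalent to a maximal order $\mathfrak o$ in a division algebra, with $|\disc\mathfrak o|\le|\disc\widetilde R|$. Every $\mathfrak o$-lattice is a direct sum of right ideals. By Minkowski's theorem, each nonzero right ideal $\mathfrak b$ contains an element $x\ne0$ with $[\mathfrak b:x\mathfrak o]\le c|\disc\mathfrak o|^{1/2}$. The constant is uniform because there are finitely many possibilities for the real algebra $\mathfrak o\otimes\mathbb R$. So $\mathfrak b$ is isomorphic to a lattice containing $\mathfrak o$ with index at most $(2M)^c$, and there are at most $(2M)^c$ such lattices.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:rigid}}\label{subsection:proof-rigid}
Let $A$ be as in the theorem. By Lemma~\ref{lemma:bad-places}, its set $S$ of bad places has degree at most $96h$. So there are $O(q^{96h})$ possibilities for $S$, and we fix one.

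Choose a principal polarization on $B=(A\times A^\vee)^4$. Then $\height(B)\le8h$. By Lemma~\ref{lemma:m}, every invertible subsheaf of $\sL(B)$ has degree at most $\mu$. Proposition~\ref{proposition:polarized} with $d=8g$ leaves $O(e^{ch}q^{c\mu})$ possibilities for $B$.

An abelian variety admitting an isogeny of degree prime to $p$ from $B^8$ has good reduction outside $S$ and has Lie algebra bundle $\sL(B)^{\oplus8}$. By Proposition~\ref{proposition:polarized} with $d=64g$, the hypothesis of Lemma~\ref{lemma:discriminant} therefore holds with $M=O(e^{ch}q^{c\mu})$. Since $A$ is a direct factor of $B$, Lemma~\ref{lemma:factors} leaves $O(e^{ch}q^{c\mu})$ possibilities for $A$ once $B$ is fixed. Multiplying the three counts proves the theorem.\qed

\end{document}
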